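\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}^3}
\def\B{\mathcal{B}}
\def\F{\mathbf{F}}
\def\hx{\hat x}
\def\p{\partial}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\loc{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Classification of Ground States for the Yang--Mills--Higgs Energy with a Small Higgs Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $SU(2)$ Yang--Mills--Higgs energy on $\R$ with Higgs mass $\beta>0$. For small $\beta$, we show that the 't~Hooft--Polyakov monopole minimizes the energy among all configurations of charge one, and that it is the only minimizer up to translations and gauge transformations. In a range of $\beta$ that does not depend on the charge $k$, we also show that the least energy in charge $k$ is exactly $|k|$ times the monopole mass, and that it is not attained if $|k|\geq2$. A three-term expansion of this energy as $\beta\to0$ follows.
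\end{abstract}

\noindent{\it Keywords:} 't~Hooft--Polyakov monopole; Small Higgs mass; Ground states; Uniqueness; Nonexistence

\section{Introduction}
This paper is about the minimizers of the $SU(2)$ Yang--Mills--Higgs energy
\begin{equation}\label{energy}
I_\beta(A,\Phi)=\int_{\R}\Big[\frac12|\B|^2+\frac12|D\Phi|^2+\frac{\beta^2}{8}\big(1-|\Phi|^2\big)^2\Big]dx .
\end{equation}
We identify $\mathfrak{su}(2)$ with $(\R,\times)$, so that the connection $A=(A_1,A_2,A_3)$ and the Higgs field $\Phi$ consist of maps $\R\to\R$, and
\[
D_j=\p_j+A_j\times,\qquad F_{ij}=\p_iA_j-\p_jA_i+A_i\times A_j,\qquad \B=-(F_{23},F_{31},F_{12}).
\]
The parameter $\beta>0$ is the mass of the Higgs field, in units of the mass of the vector bosons. A \emph{configuration} is a smooth pair $c=(A,\Phi)$ of finite energy. Its charge
\[
k(c)=\frac1{4\pi}\int_{\R}\B\cdot D\Phi\,dx
\]
is an integer (cf. \cite{JT,Gr}). Energy and charge are invariant under translations and under gauge transformations $g:\R\to SO(3)$, which act by $\Phi\mapsto g\Phi$ and $D\mapsto gDg^{-1}$. The ground state energy in charge $k$ is
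\begin{equation}\label{inf}
E_k(\beta):=\inf\big\{I_\beta(c):\ k(c)=k\big\},
\end{equation}
and a configuration attaining it is called a ground state.

The functional \eqref{energy} is the basic model for magnetic monopoles, see \cite{JT,MS}. In 1974, 't~Hooft \cite{tH} and Polyakov \cite{Po} introduced the spherically symmetric ansatz
\begin{equation}\label{ansatz}
A_j=(K(r)-1)\,\hx\times\p_j\hx,\qquad \Phi=h(r)\hx,\qquad r=|x|,\quad \hx=x/r,
\end{equation}
on which the energy equals
\begin{equation}\label{radial}
4\pi\int_0^\infty\Big[K'^2+\frac{(1-K^2)^2}{2r^2}+\frac{r^2h'^2}{2}+K^2h^2+\frac{\beta^2r^2}{8}(1-h^2)^2\Big]dr .
\end{equation}
It is known (cf. \cite{TFS,Ra}) that \eqref{radial} has a minimizer with $0\leq K,h\leq1$, and that such a minimizer defines a smooth critical point of \eqref{energy} with charge one. We fix one, denote it by $c_\beta=(A_\beta,\Phi_\beta)$, and call it the 't~Hooft--Polyakov monopole. Its mass is $M(\beta):=I_\beta(c_\beta)$.

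When $\beta=0$ and $|\Phi|\to1$ at infinity, the ground states of charge $k\geq0$ are the solutions of the Bogomolny equation \cite{Bo}
\begin{equation}\label{bog}
\B=D\Phi\quad\text{in }\R .
\end{equation}
They exist for every $k$ and have been classified (cf. \cite{JT,Hi,Do,AH}). For $k=1$ one obtains the Prasad--Sommerfield solution $c_0=(A_0,\Phi_0)$ of \cite{PS}, which is \eqref{ansatz} with
\[
K_0=\frac{r}{\sinh r},\qquad h_0=\coth r-\frac1r .
\]
For $\beta>0$ there is no first order equation, and two questions have remained since the 1970s.
\begin{enumerate}
\item Is $c_\beta$ the ground state of charge one when no symmetry is imposed?
\item Do like monopoles fail to bind, in the sense that $I_\beta(c)>|k|M(\beta)$ for every configuration of charge $|k|\geq2$?
\end{enumerate}
Both answers are expected to be positive. Concerning the first question, Baacke \cite{Ba} checked the linear stability of $c_\beta$ numerically. Androulakis and Dostoglou \cite{AD1,AD2} proved that the Hessian at $c_\beta$ is nonnegative for small $\beta$, and gave a criterion for continuing this property in $\beta$. These results only concern infinitesimal perturbations of $c_\beta$. The evidence for the second question consists of formal computations of the force between distant monopoles (cf. \cite{Ma,MS}) and of numerical work on axially symmetric solutions \cite{KKT}. For constructions of other critical points with $\beta>0$ we refer to \cite{ST,CFL,Bad}. We are not aware of any $\beta>0$ for which either question has been answered. Our purpose is to answer both for all small $\beta$.

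\subsection{Main results}
Our first result identifies the ground states of charge one.

\begin{Theorem}\label{T1}
There exists $\beta_0>0$ such that for $0<\beta<\beta_0$, every configuration $c$ of charge one satisfies
\[
I_\beta(c)\geq M(\beta),
\]
with equality if and only if $c$ is gauge equivalent to a translate of $c_\beta$. In particular, a ground state of charge one exists, and up to these symmetries it is unique and spherically symmetric.
\end{Theorem}

We take the strategy for Theorem \ref{T1} from Guo, Wu and Yao \cite{GWY}, who proved uniqueness and symmetry for the magnetopolaron in a weak field, building on Bonheure, Nys and Van Schaftingen \cite{BNV}. One proves convergence to the ground state of a limiting problem, fixes the parameters of the symmetry group, and shows that a normalized difference tends to a zero mode of the limit, which nondegeneracy then excludes. Related uniqueness and symmetry results for magnetic skyrmions are obtained in \cite{DMSS}.

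Two obstacles arise for \eqref{energy}. The symmetry group is infinite dimensional, and the limit is singular, since $I_\beta(c_0)=\infty$ for all $\beta>0$. We deal with them by a gauge which is of Coulomb type near the zero of $\Phi$ and aligns $\Phi$ with $\hx$ elsewhere. We also compare energies instead of equations. This makes an existence theory unnecessary, and it gives a sharp lower bound in large balls with no boundary condition (Proposition \ref{P3}). That bound leads to our second result.

\begin{Theorem}\label{T2}
There exists $\beta_0>0$, independent of $k$, such that for $0<\beta<\beta_0$,
\[
E_k(\beta)=|k|\,M(\beta)\quad\text{for all }k\in\mathbb Z .
\]
If $|k|\geq2$, then every configuration $c$ of charge $k$ satisfies $I_\beta(c)>|k|M(\beta)$, and so there is no ground state of charge $k$.
\end{Theorem}

The mechanism behind Theorem \ref{T2} is that two monopoles at distance $r$ interact through the repulsive potential $4\pi Y(r)$, where
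\begin{equation}\label{Y}
Y(r)=\frac{1-e^{-\beta r}}{r}.
\end{equation}
Compactness alone cannot exploit this, because $r$ and $k$ may be arbitrarily large for fixed $\beta$. We first discard the regions where the energy far exceeds the Bogomolny bound. In the remaining region the charge is carried by small clusters of positive degree. We then test the charge density against a sum of screened copies of $Y$, in the spirit of Onsager's smearing argument \cite{On}. The gain is proportional to the sum of the inverse distances to nearest neighbors, and Proposition \ref{P3} makes all errors smaller than this sum.

\begin{Remark}
The map $\Phi\mapsto-\Phi$ reverses the charge and preserves the energy. Thus Theorems \ref{T1} and \ref{T2} list all ground states for small $\beta$: the vacuum, the monopole and the antimonopole. Our $\beta_0$ is not explicit, and we do not treat $\beta\geq\beta_0$.
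\end{Remark}

The last result concerns the size of the ground state energy.

\begin{Theorem}\label{T3}
As $\beta\to0$, uniformly in $k\neq0$,
\begin{equation}\label{exp}
\frac{E_k(\beta)}{4\pi|k|}=1+\frac\beta2+\frac12\beta^2\ln\beta+o(\beta^2|\ln\beta|).
\end{equation}
\end{Theorem}

For the radial mass $M(\beta)$, this expansion was found by matched asymptotics in \cite{Ga,FOR}.

Section \ref{S2} contains the basic identities and the compactness results. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4}, and Theorem \ref{T3} in Section \ref{S5}.

\section{Compactness of Low Energy Configurations}\label{S2}
This section sets up the notation and the known results that we use. The limit $\beta\to0$ is studied in Subsection \ref{S21}.

We always take $0<\beta\leq1$, and we write $\ell=1/\beta$, $B_s=B_s(0)$ and $B_\infty=\R$. Put
\[
w=\frac{1-|\Phi|^2}{2},\qquad G=\B-D\Phi,\qquad \rho=\B\cdot D\Phi .
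\]
The integrand $e$ of \eqref{energy} satisfies $|\rho|\leq e$ and $e-\rho=\frac12|G|^2+\frac12\beta^2w^2$. For $X\subset\R$ we define the energy and the deficit in $X$ by
\[
I(c;X)=\int_Xe,\qquad \delta(c;X)=\int_X(e-\rho),
\]
and we omit $c$ when it is clear. Thus $I_\beta(c)=4\pi k(c)+\delta(c;\R)$. We also set $m(\beta)=M(\beta)-4\pi$.

We call a configuration \emph{reduced} if
\begin{equation}\label{higgs}
|\Phi|\leq1\quad\text{and}\quad\sum_jD_jD_j\Phi+\beta^2w\Phi=0\quad\text{in }\R .
\end{equation}

\begin{Lemma}\label{Lred}
For each configuration $(A,\Phi)$ there is a reduced configuration $(A,\Phi')$ of the same charge with $I_\beta(A,\Phi')\leq I_\beta(A,\Phi)$, the inequality being strict unless $(A,\Phi)$ is reduced.
\end{Lemma}

\noindent{\bf Proof.}
Minimize $I_\beta(A,\Phi+\phi)$ over all $\phi\in L^6$ with $D\phi\in L^2$. Kato's and Sobolev's inequalities give $\|\phi\|_6\leq C\|D\phi\|_2$, so a minimizer exists by lower semicontinuity. The Bianchi identity $\sum_jD_j\B_j=0$ gives $\int\B\cdot D\phi=0$, so the charge is unchanged. Every minimizer $\Phi'$ has $|\Phi'|\leq1$, since otherwise $\Phi'/\max(1,|\Phi'|)$ is admissible and has less energy. Hence every minimizer solves \eqref{higgs} and is smooth. \qed

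\vspace{5pt}

Let $c$ be reduced. The Bianchi identity gives $\rho=\dv(\Phi\cdot\B)=\dv(\Phi\cdot G)-\Delta w$. Therefore, for bounded $f\in L^6$ with $\nabla f,\Delta f\in L^2$ and any positive weight $\theta(x)$,
\begin{equation}\label{dual}
\int f\rho=-\int\big[(\Phi\cdot G)\cdot\nabla f+w\Delta f\big]\leq\int_{\{J(f)>0\}}\Big[\theta\,(e-\rho)+\frac{J(f)}{\theta}\Big],
\end{equation}
where
\[
J(f):=\frac12|\nabla f|^2+\frac{(\Delta f)^2}{2\beta^2}.
\]
Taking a cutoff function for $f$, we get for $s\geq\ell$ and $0<\vartheta<1$,
\begin{equation}\label{local}
I(B_{\vartheta s}(x))\leq\delta(B_s(x))+C_\vartheta\big(s\,\delta(B_s(x))\big)^{1/2}.
\end{equation}
The function \eqref{Y} is positive and decreasing, and it satisfies
\begin{equation}\label{Yprop}
\begin{gathered}
Y(0)=\beta,\qquad |Y'|\leq\min\big(\beta^2/2,\,r^{-2}\big),\qquad -\Delta Y=\beta^2e^{-\beta r}/r,\\
(-\Delta+\beta^{-2}\Delta^2)Y=4\pi\delta_0,\qquad \int|\nabla Y|^2=\int J(Y)=2\pi\beta .
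\end{gathered}
\end{equation}

We use Uhlenbeck's theorems \cite{Uh,We} in the following form. If $s^{1/2}\|F\|_{L^2(B_s)}$ is below an absolute constant, then there is a \emph{Coulomb gauge} on $B_s$, in which $\dv A=0$, the normal component of $A$ vanishes on $\p B_s$, and $\|\nabla A\|_2+s^{-1/2}\|A\|_3\leq C\|F\|_2$. Moreover, a sequence of connections on $\R$ with curvatures bounded in $L^2_\loc$ has a subsequence which converges weakly in $H^1_\loc$ after gauge transformations. In a Coulomb gauge, \eqref{higgs} reads
\begin{equation}\label{higgsC}
\Delta\Phi+2\sum_j\p_j(A_j\times\Phi)+\sum_jA_j\times(A_j\times\Phi)+\beta^2w\Phi=0 .
\end{equation}
Since $A\in L^6$ and $|\Phi|\leq1$, interior estimates bound $\Phi$ first in $W^{1,6}$ and then in $H^2$. Hence reduced configurations satisfy
\begin{equation}\label{reg}
\|D\Phi\|_{L^6(B_1(x))}+\big\||\Phi|\big\|_{C^{1/2}(B_1(x))}\leq C(E)\quad\text{if }I(B_2(x))\leq E .
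\end{equation}
As $w\in L^2$, it follows that the set $Z:=\{|\Phi|\leq1/2\}$ is compact.

Where $\Phi\neq0$, let $\mathbf n=\Phi/|\Phi|$. We recall 't~Hooft's identity \cite{tH}
\begin{equation}\label{thooft}
\mathbf n\cdot F_{ij}-\mathbf n\cdot(D_i\mathbf n\times D_j\mathbf n)=\p_i(\mathbf n\cdot A_j)-\p_j(\mathbf n\cdot A_i)-\mathbf n\cdot(\p_i\mathbf n\times\p_j\mathbf n).
\end{equation}
It shows that the vector field $\mathbf t_i=\mathbf n\cdot\B_i+\frac12\sum_{j,l}\epsilon_{ijl}\,\mathbf n\cdot(D_j\mathbf n\times D_l\mathbf n)$ is divergence free, and that its flux through a closed surface is $4\pi$ times the degree of $\mathbf n$. Fix a smooth function $\gamma$ with $\gamma=0$ on $[0,\frac14]$ and $\gamma=1$ on $[\frac12,1]$, and put
\[
\kappa=\frac1{4\pi}\dv\big(\gamma(|\Phi|)\mathbf t\big).
\]
Then $\kappa$ is supported in $Z$, and $\int_U\kappa=\deg(\Phi,U,0)$ for bounded open sets $U$ with $\p U\cap Z=\emptyset$. Since $|\gamma\mathbf t-\Phi\cdot\B|\leq C(w|\B|+|D\Phi|^2)$, every compactly supported Lipschitz function $f$ satisfies
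\begin{equation}\label{kappa}
\Big|\int f(4\pi\kappa-\rho)\Big|\leq C\int|\nabla f|\big(w|\B|+|D\Phi|^2\big)\leq C\ell\int|\nabla f|\,e .
\end{equation}
In particular $\int\kappa=k(c)$.

It is convenient to set $A_4=\Phi$, $\p_4=0$ and $F_{j4}=D_j\Phi$, and to write $\F=(F_{\mu\nu})_{\mu<\nu\leq4}$. For $\psi=(a,\phi)=(\psi_\mu)_{\mu\leq4}$ we have
\[
\F(c+\psi)=\F(c)+d_c\psi+\psi\wedge\psi,\qquad(d_c\psi)_{\mu\nu}=D_\mu\psi_\nu-D_\nu\psi_\mu,\quad(\psi\wedge\psi)_{\mu\nu}=\psi_\mu\times\psi_\nu .
\]
For $\xi:\R\to\R$, we call $\nabla_c\xi=(D_\mu\xi)_{\mu\leq4}=(D\xi,\Phi\times\xi)$ a gauge mode. Let $\mathcal D$ be the linearization of $G$ at $c_0$. It annihilates gauge modes. The following facts on the limiting problem are classical.

\begin{Lemma}\label{LBPS}
\begin{enumerate}
\item (\cite{JT,Hi,Do,AH}) A smooth solution of \eqref{bog} with $D\Phi\in L^2$ and $|\Phi|\to1$ at infinity has $\int\rho=4\pi q$, where $q\geq0$ is the degree of $\Phi$ on large spheres. If $q=0$, then $|\Phi|\equiv1$. If $q=1$, then the solution is gauge equivalent to a translate of $c_0$.
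\item (\cite{Wei,Ta,AH}) The space $\{\psi\in L^2:\mathcal D\psi=0,\ \nabla_{c_0}^*\psi=0\}$ has dimension four. It is spanned by the translation modes $\psi^{(j)}=(F_{j\nu}(c_0))_{\nu\leq4}$, $j=1,2,3$, and the gauge mode $\nabla_{c_0}\Phi_0$.
\end{enumerate}
\end{Lemma}

\subsection{Convergence as $\beta\to0$}\label{S21}
We start with an upper bound for the monopole mass.

\begin{Lemma}\label{Lup}
We have $0\leq m(\beta)\leq2\pi\beta+2\pi\beta^2\ln\beta+C\beta^2$. In particular, $m(\beta)\leq2\pi\beta$ for small $\beta$.
\end{Lemma}

\noindent{\bf Proof.}
Use $K=K_0$ and $h=1-u$ in \eqref{radial}, where $u=(1-h_0)e^{-\beta r}\leq\min(1,e^{-\beta r}/r)$. Then $G=-D(y\hx)$ with
\[
y=h-h_0=Y\Big(1-\frac{2r}{e^{2r}-1}\Big).
\]
By \eqref{Yprop}, $\frac12\int|G|^2=\frac12\int|\nabla y|^2+\int K_0^2y^2r^{-2}=\pi\beta+O(\beta^2)$. Moreover, $w^2=u^2-u^3+u^4/4$, where $\int u^2\leq2\pi/\beta$, $\int u^3=-4\pi\ln\beta+O(1)$ and $\int u^4=O(1)$. Adding the two parts of the deficit gives the bound. \qed

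\vspace{5pt}

Fix $\Lambda\geq7$. A point $x$ is called \emph{light} for a reduced configuration if
\[
\delta(B_{4\ell}(x))\leq\Lambda\beta,
\]
and \emph{heavy} otherwise. By \eqref{local}, there is an absolute constant $C_0$ such that
\begin{equation}\label{light}
I(B_{2\ell}(x))\leq C_0\sqrt\Lambda\quad\text{if $x$ is light and }\beta\leq\Lambda^{-1/2}.
\end{equation}
Until the end of Section \ref{S3}, constants may depend on $\Lambda$.

\begin{Proposition}\label{P2}
Let $\beta_n\to0$, and let $c_n=(A_n,\Phi_n)$ be reduced for the parameter $\beta_n=1/\ell_n$.
\begin{enumerate}
\item Suppose that $I(c_n;B_{\ell_n})$ is bounded and $\delta(c_n;B_{\ell_n})\to0$. Then, along a subsequence and after gauge transformations, $A_n\rightharpoonup A$ in $H^1_\loc$ and $\Phi_n\rightharpoonup\Phi$ in $H^2_\loc$, where $(A,\Phi)$ is as in Lemma \ref{LBPS}(1). Also $\F(c_n)\to\F(A,\Phi)$ in $L^2_\loc$.
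\item Suppose that for some $s_n\in[2\ell_n,\infty]$,
\begin{equation}\label{hyp}
\Phi_n(0)=0,\qquad\text{all points of $B_{s_n}$ are light},\qquad I(c_n;B_{s_n})\leq M(\beta_n).
\end{equation}
Then (1) holds with $(A,\Phi)=c_0$, and there is $R_0$ such that $|\Phi_n|>1/2$ on $B_{s_n}\setminus B_{R_0}$ for large $n$.
\end{enumerate}
\end{Proposition}

\noindent{\bf Proof.}
(1) The weak convergence follows from Uhlenbeck's theorems and \eqref{higgsC}. It implies that $D\Phi_n$ converges in $L^2_\loc$, and then so does $\B_n=D\Phi_n+G_n$. The limit solves \eqref{bog}, has $D\Phi\in L^2$, and is smooth in a suitable gauge by elliptic regularity. Since
\[
\|w_n\|_{L^6(B_{\ell_n})}\leq C\big(\|\nabla w_n\|_{L^2(B_{\ell_n})}+\beta_n\|w_n\|_{L^2(B_{\ell_n})}\big)\leq C,
\]
the limit has $w\in L^6$. The H\"older bound in \eqref{reg} then gives $|\Phi|\to1$ at infinity.

(2) Part (1) applies by \eqref{light}. The limit has $\Phi(0)=0$ and $4\pi q\leq\lim M(\beta_n)=4\pi$. Hence $q=1$, and the limit is $c_0$ after a change of gauge. Suppose that $|\Phi_n(x_n)|\leq1/2$ along a subsequence, with $x_n\in B_{s_n}$ and $|x_n|\to\infty$. Applying (1) with center $x_n$, we obtain a limit whose Higgs field has modulus at most $1/2$ at the origin and $1$ at infinity. This limit has positive energy in every half-space whose boundary contains the origin. Along a subsequence, the balls $B_{|x_n|}-x_n$ exhaust such a half-space. Thus $I(c_n;B_{s_n})$ stays above a number greater than $4\pi$, which contradicts \eqref{hyp}. \qed

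\begin{Lemma}\label{Lrad}
As $\beta\to0$, $c_\beta\to c_0$ in $C^\infty_\loc$. For small $\beta$, $r\geq1$ and $s\geq\ell$, the profile of $c_\beta$ satisfies
\begin{equation}\label{decay}
K+|K'|\leq Ce^{-r/4},\qquad1-h\leq\frac{Ce^{-\beta r/2}}{r},\qquad|h'|\leq\frac{Ce^{-\beta r/4}}{r^2},
\end{equation}
\begin{equation}\label{tail}
I(c_\beta;B_s)\geq M(\beta)-\frac{2\pi}{s}-\frac{C\ell}{s^2}.
\end{equation}
\end{Lemma}

\noindent{\bf Proof.}
By Lemma \ref{Lup}, any sequence $c_{\beta_n}$ with $\beta_n\to0$ satisfies \eqref{hyp} with $s_n=\infty$. The gauge invariant quantities $|\Phi_\beta|=h$ and $|D\hx|=\sqrt2K/r$ therefore converge locally, away from the origin, to those of $c_0$, and $h>1/2$ outside a fixed ball. By \eqref{radial}, $A_\beta$ is bounded in $H^1_\loc$. Since $\dv A_\beta=0$, the field equations are elliptic and the convergence is smooth. The radial equations are
\begin{equation}\label{ode}
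K''=\Big(h^2-\frac{1-K^2}{r^2}\Big)K,\qquad\Big(-\Delta+\frac{\beta^2}{2}h(1+h)\Big)(1-h)=\frac{2K^2h}{r^2}.
\end{equation}
Thus $K/16\leq K''\leq K$ outside a fixed ball, which gives the bounds on $K$ and $K'$. Next, $(-\Delta+\beta^2/4)(1-h)\leq Ce^{-r/2}r^{-2}$ in $\R$, and the maximum principle gives the bound on $1-h$. Integrating the second equation from infinity gives the bound on $h'$. Inserting \eqref{decay} into \eqref{radial} yields \eqref{tail}. \qed

\section{Uniqueness and Symmetry of Ground States}\label{S3}
We deduce Theorem \ref{T1} from the second part of the following proposition. Its first part is needed in Section \ref{S4}.

\begin{Proposition}\label{P3}
Let $\beta$ be sufficiently small and $s\in[2\ell,\infty]$. Suppose that $c$ is reduced, $\Phi(0)=0$, and all points of $B_s$ are light.
\begin{enumerate}
\item If $s<\infty$, then $I(c;B_s)\geq M(\beta)-2\pi/s-C\ell/s^2$.
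\item If $s=\infty$ and $I_\beta(c)\leq M(\beta)$, then $c$ is gauge equivalent to $c_\beta$.
\end{enumerate}
\end{Proposition}

The proof needs two lemmas. For $\psi=(a,\phi)$ we write $a=\alpha\hx+a^\perp$, where $\alpha=\hx\cdot a$ is a real one-form. The first lemma extends the nondegeneracy of $c_0$ to perturbations that may grow.

\begin{Lemma}\label{Lnd}
Let $\psi=(a,\phi)\in L^2_\loc$ satisfy $d_{c_0}\psi\in L^2$, and let $\|\psi\|_{L^2(B_R)}$ grow at most polynomially in $R$. Suppose that outside some ball, $a^\perp\in L^2$ and $\phi=\eta\hx$ with $\eta\in L^6$. If
\begin{equation}\label{Q0}
\frac12\int|d_{c_0}\psi|^2+\int\F(c_0)\cdot(\psi\wedge\psi)\leq0,
\end{equation}
then $\psi=\sum_jy_j\psi^{(j)}+\nabla_{c_0}\xi$ for some $y\in\R$ and $\xi\in H^1_\loc$.
\end{Lemma}

\noindent{\bf Proof.}
Expand the identity $\frac12|\F|^2=\frac12|G|^2+\dv(\Phi\cdot\B)$ to second order at $c_0$. This gives
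\[
\frac12|d_{c_0}\psi|^2+\F(c_0)\cdot(\psi\wedge\psi)=\frac12|\mathcal D\psi|^2+\dv(\phi\cdot\B'+\Phi_0\cdot\B''),
\]
where $\B'$ and $\B''$ are the parts of $\B(c_0+\psi)$ that are linear and quadratic in $a$. Since $\curl a$ and $\nabla\phi$ belong to $L^2_\loc$, mollification shows that this holds for our $\psi$ in distributions. Outside a ball, the field under the divergence is bounded by $C(|\eta||d_{c_0}\psi|+|a^\perp|^2)\in L^{3/2}+L^1$. It does not contribute when we integrate against cutoffs on larger and larger balls. Hence \eqref{Q0} implies $\mathcal D\psi=0$.

For large $r$, the $\hx$-component of this equation is $\curl\alpha+\nabla\eta=O(K_0|a^\perp|)$. Let $\chi$ be smooth, zero on a large ball and one near infinity. Then
\[
\mathbf j:=\curl(\chi\alpha)+\nabla(\chi\eta)\in L^{6/5}\cap L^2 .
\]
By Liouville's theorem and the Hardy--Littlewood--Sobolev inequality, $\chi\eta=\Delta^{-1}\dv\mathbf j\in L^2$. The field $-\curl\Delta^{-1}\mathbf j\in L^2$ has the same curl as $\chi\alpha$. So $\chi\alpha-d\tau\in L^2$ for some $\tau\in H^1_\loc$, and $\|\tau\|_{L^2(B_R)}$ grows at most polynomially by Poincar\'e's inequality. Since $D\hx$ decays exponentially, $\psi-\nabla_{c_0}(\chi\tau\hx)\in L^2$.

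Now subtract from this field its orthogonal projection onto the $L^2$ closure of $\nabla_{c_0}C_c^\infty$. By Kato's and Sobolev's inequalities, that closure consists of gauge modes. The remainder lies in the space described in Lemma \ref{LBPS}(2), which proves the claim. \qed

\vspace{5pt}

For $c=c_\beta+\psi$ we write $\Theta=\F(c)-\F(c_\beta)$. Using the field equations of $c_\beta$ and $w-w_\beta=-\Phi_\beta\cdot\phi-|\phi|^2/2$, we obtain the exact formula
\begin{equation}\label{exact}
I(c;B_t)-I(c_\beta;B_t)=\mathcal Q_t(\psi)+\int_{\p B_t}\sum_{j,\nu}\hx_jF_{j\nu}(c_\beta)\cdot\psi_\nu,
\end{equation}
where
\[
\mathcal Q_t(\psi)=\int_{B_t}\Big[\frac12|\Theta|^2+\frac{\beta^2}{2}(w-w_\beta)^2+\F(c_\beta)\cdot(\psi\wedge\psi)-\frac{\beta^2}{2}w_\beta|\phi|^2\Big].
\]

\begin{Lemma}\label{Lpos}
Let $\beta_n\to0$, let $c_n$ be reduced and satisfy \eqref{hyp}, and let $t_n\in[\ell_n,s_n]$. Along a subsequence, there are gauges on $B_{s_n}$ in which $c_n=c_{\beta_n}+\psi_n$ has the following properties: $\Phi_n=|\Phi_n|\hx$ for $r\geq1$, and either $\psi_n=0$ on $B_{t_n}$ or $\mathcal Q_{t_n}(\psi_n)>0$.
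\end{Lemma}

\noindent{\bf Proof.}
We abbreviate $\beta=\beta_n$ and pass to subsequences freely. Fix a small $r_0\in(0,1/4)$, and put $V=B_{4r_0}$ and $V'=V\setminus B_{2r_0}$. For $j=0,1$, let $\chi_j$ be a smooth function which is zero on $B_{(j+1)r_0}$ and one outside $B_{(j+2)r_0}$.

\vspace{4pt}
\noindent{\it Step 1. The gauge near the origin.}
Start from the gauges of Proposition \ref{P2}(2). If $r_0$ is small, there are transformations $g_n$, bounded in $H^2(V)$, which put $A_n$ into Coulomb gauge on $V$. Their weak limit $g$ maps $A_0$ to a Coulomb connection $A'$. In matrix notation, $dg=gA_0-A'g$. Both $A_0$ and $A'$ are divergence free and tangent to $\p V$. Hence, if $\bar g$ is the mean of $g$,
\begin{equation}\label{const}
\int_V|dg|^2=\int_V\big\langle dg,(g-\bar g)A_0-A'(g-\bar g)\big\rangle\leq C\big(\|A_0\|_{L^3(V)}+\|A'\|_{L^3(V)}\big)\int_V|dg|^2 .
\end{equation}
So $g$ is constant if $r_0$ is small. Compose $g_n$ with a constant rotation that minimizes the $L^2(V)$ distance from the Higgs field to $\Phi_\beta$. Since the values of $\Phi_0$ span $\R$, we then have $g_n\rightharpoonup\mathrm{Id}$ in $H^2(V)$. We extend $g_n$ to $\R$ by extending its logarithm. This gives representatives $\hat c_n=c_\beta+\hat\psi_n$, with $\hat\psi_n=(\hat a_n,\hat\phi_n)\rightharpoonup0$ in $H^1_\loc\times H^2_\loc$, such that
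\begin{equation}\label{slice}
\dv\hat a_n=0\ \text{in }V,\qquad\sum_jx_j\hat a_{n,j}=0\ \text{on }\p V,\qquad\int_V\hat\phi_n\times\Phi_\beta=0,\qquad\hat\phi_n(0)=0 .
\end{equation}

\noindent{\it Step 2. The gauge away from the origin.}
By Proposition \ref{P2}(2), $|\Phi_n|$ is bounded below on $B_{s_n}\setminus B_{r_0}$, uniformly in $n$. Let $\xi_n(x)$ be the rotation vector of the shortest rotation that takes $\hat\Phi_n/|\hat\Phi_n|$ to $\hx$. On any fixed annulus $\{r_0\leq r\leq R\}$ it is defined for large $n$, it is orthogonal to $\hx$, it tends to zero weakly in $H^2$, and
\begin{equation}\label{xi}
|\xi_n|\leq C|\hat\phi_n|,\qquad|\nabla\xi_n|\leq C(|\hat\phi_n|+|\nabla\hat\phi_n|).
\end{equation}
By homotopy lifting for $SO(3)\to S^2$ along rays, $\exp(\chi_0\xi_n)$ extends from $V$ to a gauge transformation on $B_{s_n}$ which turns the Higgs field into $|\Phi_n|\hx$ for $r\geq2r_0$. Let $\alpha_n'$ be the $\hx$-component of the resulting connection.

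It remains to fix the rotations about $\hx$. Let $T$ be the Poincar\'e homotopy operator on differential forms, averaged over base points in $B_{r_0}$ with a smooth weight. By \cite[Section 4]{IL}, $\omega=dT\omega+Td\omega$ for one-forms, $T$ maps $L^p(B_R)$ boundedly to $W^{1,p}(B_R)$ for $R\geq r_0$ and $1<p<\infty$, and
\begin{equation}\label{T}
|T\omega(x)|\leq CR^3\int_{B_R}\frac{|\omega(y)|}{|x-y|^2}\,dy\quad\text{for }x\in B_R .
\end{equation}
Put $\sigma_n=T(\chi_1\alpha_n')$, which vanishes on $B_{2r_0}$, and apply $\exp(\sigma_n\hx)$. This is the gauge of the lemma. In it, $\psi_n=(a_n,\phi_n)$ satisfies $\phi_n=\eta_n\hx$ for $r\geq2r_0$. Since $\hx\cdot A_\beta=0$, we also have there
\begin{equation}\label{alpha}
\alpha_n=\alpha_n'-d\sigma_n=(1-\chi_1)\alpha_n'+T\big(d\chi_1\wedge\alpha_n'+\chi_1d\alpha_n\big).
\end{equation}
The result does not depend on the extension chosen above. Indeed, two extensions differ by $\exp(\tau\hx)$ with $\tau=0$ on $V$, and $Td\tau=\tau$. So on any fixed ball we may use $\exp(\chi_0\xi_n)$ itself for large $n$. Then $\chi_0\xi_n\to0$ and $\sigma_n\to0$ in $W^{1,4}$ on that ball, and consequently
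\begin{equation}\label{L4}
\psi_n\to0\quad\text{in }L^4_\loc .
\end{equation}

\noindent{\it Step 3. Estimates.}
With $\Theta_n$ computed in the final gauge, define
\[
N_n^2=\|\Theta_n\|^2_{L^2(B_{t_n})}+\beta^2\|w_n-w_\beta\|^2_{L^2(B_{t_n})}+\|\hat\psi_n\|^2_{L^2(V)} .
\]
Since $\hx\cdot d\xi_n=-\xi_n\cdot d\hx$, we have $|\alpha_n'|\leq C(|\hat\psi_n|+|\xi_n||\nabla\xi_n|)$ on $V'$. As $\nabla\xi_n$ is bounded in $L^6(V')$, \eqref{xi} and \eqref{T} give
\begin{equation}\label{core0}
\|\chi_0\xi_n\|_{L^2(V)}+\|\alpha_n'\|_{L^{3/2}(V')}+\|\sigma_n\|_{L^2(V)}\leq C\|\hat\psi_n\|_{L^2(V)} .
\end{equation}
The two gauges differ on $V$ by $\tilde g_n=\exp(\sigma_n\hx)\exp(\chi_0\xi_n)$. Therefore $\|\F(\hat c_n)-\F(c_\beta)\|_{L^2(V)}\leq CN_n$. By \eqref{slice} and the div-curl estimate on $V$,
\[
\|\hat a_n\|_{H^1(V)}\leq C\|\curl\hat a_n\|_{L^2(V)}\leq CN_n+C\|\hat a_n\|_{L^4(V)}^2,
\]
and the last term can be absorbed. The Higgs components of $\F(\hat c_n)-\F(c_\beta)$ then bound $\nabla\hat\phi_n$. Subtracting the equations \eqref{higgsC} for $\hat c_n$ and $c_\beta$ gives $\|\Delta\hat\phi_n\|_{L^2(V)}\leq CN_n$. Together with \eqref{xi} and the boundedness of $T$, this yields
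\begin{equation}\label{core}
\|\hat\psi_n\|_{H^1(V)}+\|\hat\phi_n\|_{H^2(B_{r_0})}+\|\tilde g_n-\mathrm{Id}\|_{H^1(V)}+\|\psi_n\|_{L^2(V)}\leq CN_n .
\end{equation}

For $r\geq2r_0$ we have $|\eta_n|\leq C|w_n-w_\beta|$, and the Higgs components of $\Theta_n$ are
\[
\nabla\eta_n\,\hx+\eta_nK\nabla\hx+|\Phi_n|\,a_n^\perp\times\hx .
\]
Sobolev's inequality on $B_{t_n}$, whose radius is at least $1/\beta$, now gives
\begin{equation}\label{ext}
\|\chi_1\eta_n\|_{L^6(B_{t_n})}+\|a_n^\perp\|_{L^2(B_{t_n}\setminus B_{2r_0})}\leq CN_n .
\end{equation}
By \eqref{thooft}, $|d\alpha_n|\leq|\Theta_n|+C|a_n^\perp|(|D\Phi_n|+1)$ in the same region. All points there are light, so \eqref{reg} shows that $\|d\alpha_n\|_{L^{3/2}(B_R\setminus B_{2r_0})}\leq CR^{1/2}N_n$. From \eqref{T} and \eqref{alpha} we obtain
\begin{equation}\label{poly}
\|\psi_n\|_{L^2(B_R)}\leq CR^4N_n\quad\text{for }1\leq R\leq t_n .
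\end{equation}
In particular, $\psi_n=0$ on $B_{t_n}$ if $N_n=0$.

For $r\geq1$, the $\hx$-component of $\F(c_\beta)$ is $O(r^{-2})$, and it pairs only with $a_n^\perp\wedge a_n^\perp$. The other components are $O(e^{-r/4})$. Moreover, $\|w_\beta\|_{3/2}\leq C\ell$ by \eqref{decay}. Thus \eqref{core}--\eqref{poly} imply, for $R\geq1$,
\begin{equation}\label{tails}
\int_{B_{t_n}\setminus B_R}|\F(c_\beta)\cdot(\psi_n\wedge\psi_n)|\leq\frac{CN_n^2}{R^2},\qquad\beta^2\int_{B_{t_n}}w_\beta|\phi_n|^2\leq C\beta N_n^2 .
\end{equation}

\noindent{\it Step 4. The normalized difference.}
Suppose that $N_n>0$ and $\mathcal Q_{t_n}(\psi_n)\leq0$ for all large $n$. We may assume that $\psi_n/N_n\rightharpoonup\psi=(a,\phi)$ in $L^2_\loc$, and that $\hat\psi_n/N_n\to\hat\psi$ weakly in $H^1(V)$ and strongly in $L^2(V)$. By \eqref{core}, $\hat\psi$ satisfies \eqref{slice} with $\beta=0$.

By \eqref{L4}, $(\psi_n\wedge\psi_n)/N_n\to0$ in $L^{4/3}_\loc$. Hence $\Theta_n/N_n\rightharpoonup d_{c_0}\psi$, and $\curl a_n/N_n$ and $\nabla\phi_n/N_n$ are bounded in $L^{4/3}_\loc$. So $\phi_n/N_n$ converges in $L^2_\loc$, and $\curl a_n/N_n$ is precompact in $H^{-1}_\loc$. The div-curl lemma \cite{Mu} gives $(\psi_n\wedge\psi_n)/N_n^2\to\psi\wedge\psi$ in distributions. With \eqref{tails}, we conclude that
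\begin{equation}\label{lim}
0\geq\lim_{n\to\infty}\frac{\mathcal Q_{t_n}(\psi_n)}{N_n^2}=\frac12\big(1-\|\hat\psi\|_{L^2(V)}^2\big)+\int\F(c_0)\cdot(\psi\wedge\psi).
\end{equation}
Since $\|d_{c_0}\psi\|_2^2\leq1-\|\hat\psi\|_{L^2(V)}^2$, Lemma \ref{Lnd} applies and gives $\psi=\sum_jy_j\psi^{(j)}+\nabla_{c_0}\xi$.

We have $\psi=\hat\psi$ on $B_{r_0}$, so $\xi$ is continuous there and $0=\phi(0)=h_0'(0)y$. Thus $y=0$. Since $\tilde g_n\to\mathrm{Id}$ uniformly and $(\tilde g_n-\mathrm{Id})/N_n$ is bounded in $H^1(V)$, the fields $\psi$ and $\hat\psi$ differ on $V$ by a gauge mode. Hence $\hat\psi=\nabla_{c_0}\hat\xi$ with $\hat\xi\in H^1(V)$. The first two conditions in \eqref{slice} give $\int_V(\nabla\hat\xi+A_0\times\hat\xi)\cdot\nabla\hat\xi=0$. As in \eqref{const}, $\hat\xi$ is constant. The third condition gives $\int_V|\Phi_0\times\hat\xi|^2=0$, so that $\hat\psi=0$.

By \eqref{core0}, $(\tilde g_n-\mathrm{Id})/N_n\to0$ in $L^2(V)$. Thus $\psi=0$ on $V$, and so $\xi=0$ on $V$. For $r\geq2r_0$, the vector $\phi=\Phi_0\times\xi$ is parallel to $\hx$. Therefore $\xi=\tau\hx$ for a real function $\tau$, and $\alpha=d\tau$. Passing to the limit in \eqref{alpha}, and using \eqref{core0} again, we find $\alpha=T(\chi_1d\alpha)=0$. Hence $\tau=0$ and $\psi=0$. Now \eqref{lim} reads $0\geq\frac12$, a contradiction. \qed

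\subsection{Proof of Theorem \ref{T1}}

\noindent{\bf Proof of Proposition \ref{P3}.}
In both parts we may assume that $I(c;B_s)\leq M(\beta)$. It suffices to show that every sequence of such configurations with $\beta_n\to0$ has a subsequence satisfying the conclusion, with a constant independent of the sequence. By Proposition \ref{P2}(2), $|\Phi|>1/2$ on $B_s\setminus B_\ell$. In any gauge with $\Phi=|\Phi|\hx$ there, the boundary term in \eqref{exact} is bounded by an absolute multiple of
\[
b(t)=\int_{\p B_t}\big[|h'|(w+w_\beta)+|K'|(|D\Phi|+K)\big].
\]

Let $s<\infty$. Since all points of $B_s$ are light, $\|w\|^2_{L^2(B_s)}\leq2\ell^2\delta(B_s)\leq C\ell(\beta s)^3$. Also $\|w_\beta\|_2^2\leq C\ell$. By \eqref{decay} and the Cauchy--Schwarz inequality,
\[
\frac1\ell\int_{s-\ell}^sb(t)\,dt\leq C\beta(\beta s)^{3/2}e^{-\beta s/4}+Cse^{-s/8}\leq\frac{C\ell}{s^2}.
\]
Choose $t\in(s-\ell,s)$ with $b(t)\leq C\ell/s^2$. Lemma \ref{Lpos}, \eqref{exact} and \eqref{tail} then give part (1).

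Let $s=\infty$. Then $b$ is integrable at infinity, and \eqref{exact} gives $I_\beta(c)-M(\beta)=\mathcal Q_\infty(\psi)$. By Lemma \ref{Lpos}, $\psi=0$. \qed

\vspace{5pt}

\noindent{\bf Proof of Theorem \ref{T1}.}
Let $c$ have charge one and $I_\beta(c)\leq M(\beta)$, and let $c'$ be the reduced configuration given by Lemma \ref{Lred}. Then $\delta(c';\R)\leq m(\beta)\leq7\beta$, so every point is light for $\Lambda=7$. Since $\int\kappa=1$, the Higgs field of $c'$ has a zero, which we translate to the origin. By Proposition \ref{P3}(2), $c'$ is gauge equivalent to $c_\beta$. It follows that $I_\beta(c)=I_\beta(c')=M(\beta)$. Hence $c$ is reduced, and the same argument applies to $c$ itself. \qed

\section{Nonexistence of Ground States with Higher Charge}\label{S4}
This section proves Theorem \ref{T2}. Its main part is the following strict inequality.

\begin{Proposition}\label{P4}
There is $\beta_0>0$ such that $\delta(c;\R)>k\,m(\beta)$ for all $0<\beta<\beta_0$, all $k\geq2$ and all reduced configurations $c$ of charge $k$.
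\end{Proposition}

Below, $o(1)$ denotes a quantity that tends to zero as $\beta\to0$, uniformly in $c$ and $k$, with all other parameters fixed. A \emph{cluster} is a connected component $U$ of $\{x:\dist(x,Z)<\ell^{1/2}\}$, and its degree is $q(U)=\int_U\kappa\in\mathbb Z$. There are finitely many clusters, and their degrees add up to $k$.

\begin{Lemma}\label{Lcl}
Let $\beta$ be small, and let $U$ be a cluster that contains a light point of $Z$. Then
\[
\diam U=o(\ell),\qquad q(U)\geq1,\qquad\int_U\rho\geq4\pi q(U)-o(1),\qquad\int_U(|\kappa|+e)\leq C(\Lambda).
\]
\end{Lemma}

\noindent{\bf Proof.}
It suffices to prove these statements along a subsequence of any sequence $(\beta_n,c_n,U_n)$ with $\beta_n\to0$. We place the light point at the origin. By \eqref{light}, Proposition \ref{P2}(1) applies around any sequence of points of $Z_n\cap B_{\ell_n}$. Each limit has $|\Phi|\not\equiv1$, and so has energy at least $4\pi$. We can therefore select finitely many such sequences $x_n^1,\dots,x_n^J$, with diverging mutual distances and limits of degrees $q_j\geq1$, such that $Z_n\cap B_{\ell_n}$ stays within a bounded distance of them.

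It follows that $\diam U_n=O(\ell_n^{1/2})$. For large fixed $R$, the set $Z_n\cap U_n$ is covered by the balls $B_R(x_n^j)$ with $x_n^j\in U_n$. The Higgs fields converge uniformly on these balls, so $q(U_n)$ is the sum of the corresponding $q_j$. The lower bound on $\int_{U_n}\rho$ follows from the convergence of $\rho$ in $L^1$ on the balls and from $\rho\geq-(e-\rho)$ elsewhere, on letting $R\to\infty$. The last bound follows from \eqref{light}, \eqref{reg} and $|\kappa|\leq C|D\Phi|(|\B|+|D\Phi|^2)$. \qed

\begin{Lemma}\label{Liso}
For each $\eps>0$ there is $R$ such that the following holds for small $\beta$ and $s\geq R\ell$. Suppose that $c$ is reduced, $\Phi(0)=0$, all points of $B_s$ are light, $Z\cap B_s\subset B_\ell$ and $\int_{B_\ell}\kappa=1$. Then
\[
\delta(B_s)\geq m(\beta)-\frac{2\pi+\eps^2}{s}.
\]
\end{Lemma}

\noindent{\bf Proof.}
We may assume that $\delta(B_s)\leq m(\beta)\leq2\pi\beta$. Fix $\vartheta<1$ close to one. Then $\int_{B_s}w^2\leq C\ell$, and $I(B_{\vartheta s})\leq C_\vartheta(\beta s)^{1/2}$ by \eqref{local}. Let $\chi$ be a cutoff supported in $B_{\vartheta s}$ and equal to one on $B_{\vartheta^2s}$. By \eqref{kappa}, Young's inequality and Proposition \ref{P3}(1),
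\begin{align*}
\delta(B_s)&\geq\int\chi^2e-4\pi-C\int\chi|\nabla\chi|\big(w|\B|+|D\Phi|^2\big)\\
&\geq I(B_{\vartheta^2s})-4\pi-C\int|\nabla\chi|^2\big(w^2+|D\Phi|^2\big)\\
&\geq m(\beta)-\frac{2\pi}{\vartheta^2s}-C_{\vartheta,\Lambda}\frac{\ell+(\beta s)^{1/2}}{s^2}.
\end{align*}
The last fraction is at most $(R^{-1}+\beta)/s$. We choose $\vartheta$, then $R$, then $\beta$. \qed

\vspace{5pt}

\noindent{\bf Proof of Proposition \ref{P4}.}
We use parameters $L\geq8$, $\Lambda$, $\eps$ and $R$. They will be fixed in this order, and $\beta$ is taken small last. In this proof $C$ is an absolute constant and $C_L$ depends only on $L$.

\vspace{4pt}
\noindent{\it Step 1. Discarding the charge near heavy points.}
Let $\Sigma$ be the set of heavy points, which is bounded, and let $\Sigma_t=\{x:\dist(x,\Sigma)<t\ell\}$ and $\Omega=\Sigma_4$. Fix a maximal $\ell$-separated subset of $\Sigma$, with $N_\Sigma$ points. By bounded overlap,
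\begin{equation}\label{NS}
\Lambda\beta N_\Sigma\leq C\delta(\Omega).
\end{equation}
Cover $\Sigma_{L+3}$ by at most $C_LN_\Sigma$ balls $B_{2\ell}(x)$ with $\ell$-separated centers. We use \eqref{light} and \eqref{NS} for the light centers. For a heavy center, \eqref{local} gives $I(B_{2\ell}(x))\leq(1+C\Lambda^{-1/2}\ell)\,\delta(B_{4\ell}(x))$. Hence, for small $\beta$,
\[
I(\Sigma_{L+3})\leq C_L\Lambda^{-1/2}\ell\,\delta(\Omega).
\]

Call a cluster \emph{retained} if $\dist(U,\Sigma)>L\ell$, and let $\nu$ be the total degree of the retained clusters. By Lemma \ref{Lcl}, every other cluster satisfies $Z\cap U\subset\Sigma_{L+1}$. Let $0\leq\chi\leq1$ be equal to one on $\Sigma_{L+1}$ and to zero outside $\Sigma_{L+2}$, with $|\nabla\chi|\leq\beta$. Then
\[
k-\nu=\int\chi\kappa-\sum_{U\text{ retained}}\int_U\chi\kappa .
\]
A retained cluster that meets the support of $\chi$ lies in $\Sigma_{L+3}$. By Lemma \ref{Lcl}, it satisfies $\int_U\chi\kappa\geq-o(1)\geq-I(U)$. Using \eqref{kappa} for the first integral, we get $k-\nu\leq C\,I(\Sigma_{L+3})$, and so
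\begin{equation}\label{discard}
(k-\nu)\,m(\beta)\leq C_L\Lambda^{-1/2}\delta(\Omega).
\end{equation}

\noindent{\it Step 2. Screened potentials.}
Choose a zero of $\Phi$ in each retained cluster $U$ and repeat it $q(U)$ times. This gives points $z_1,\dots,z_\nu$. Let $d_2(x)$ be the second smallest of the numbers $|x-z_i|$, with $d_2=\infty$ if $\nu\leq1$, and put
\[
\la(x)=\max\Big\{\ell,\ \min\Big(d_2(x),\frac{\dist(x,\Sigma)}{L}\Big)\Big\},\qquad\la_i=\la(z_i),\qquad S=\sum_{i=1}^\nu\frac1{\la_i}.
\]
Since $k\geq2$, either $\Sigma\neq\emptyset$ or $\nu=k\geq2$. So $\la$ is finite and $1$-Lipschitz. Moreover,
\begin{equation}\label{sep}
L\la_i\leq\dist(z_i,\Sigma),\qquad\la_i\leq\max(\ell,|z_i-z_j|)\quad\text{for }j\neq i .
\end{equation}
By \eqref{light} and Lemma \ref{Lcl}, each ball $B_{\la_i/2}(z_i)$ contains at most $Q:=C\sqrt\Lambda$ of the points. Hence, for $x\in\R$, $u>0$ and $t\geq1$, at most $CQt^3$ indices satisfy $u\leq\la_i<2u$ and $|x-z_i|\leq t\la_i$. The latter inequality also forces $\la_i\geq\la(x)/(1+t)$. Summing over dyadic $u$ and $t$, we obtain
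\begin{equation}\label{sum}
\sum_i\la_i^{-p}e^{-|x-z_i|/(8\la_i)}\leq CQ\la(x)^{-p},\qquad p=1,2,3 .
\end{equation}

Fix a smooth radial probability density $\omega$ supported in $\{4\leq r\leq8\}$, and set
\[
\omega_i=\la_i^{-3}\omega\big((\cdot-z_i)/\la_i\big),\qquad f_i=Y(\cdot-z_i)-Y*\omega_i,\qquad f=\sum_if_i .
\]
Since $Y$ is superharmonic, $f_i\geq0$. Write $r_i=|x-z_i|$. We have $|\nabla^p(Y*\omega_i)|\leq C\la_i^{-1-p}$ everywhere. For $r_i>8\la_i$, the mean value formulas for $-\Delta$ and $-\Delta+\beta^2$ show that $f_i=\gamma_ie^{-\beta r_i}/r_i$ with $0\leq\gamma_i\leq e^{8\beta\la_i}$. Using the first fact for $r_i\leq16\la_i$ and the second otherwise, we get
\begin{equation}\label{fi}
|\nabla^pf_i|\leq C(\ell+r_i)^{-1-p}e^{-r_i/(4\la_i)}
\end{equation}
for $p=0,1$, and for $p=2$ if $r_i\geq\ell/2$. At most $CQ$ indices have $r_i<\la_i/4$, because their $\la_i$ are comparable to $\la(x)$. Thus \eqref{sum} gives
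\begin{equation}\label{fsup}
0\leq f\leq CQ\beta,\qquad|\nabla f|\leq CQ\beta^2 .
\end{equation}
On $\Omega$ we have $r_i\geq(L-4)\la_i$ for all $i$. By \eqref{sum}, \eqref{fi} and \eqref{NS}, we can fix $L$ so large that
\begin{equation}\label{JO}
\int_\Omega J(f)\leq CQ^2e^{-L/4}\beta N_\Sigma\leq Ce^{-L/4}\delta(\Omega)\leq\frac1{32}\delta(\Omega).
\end{equation}

Consider the functional $X(f)=4\pi\sum_if(z_i)-\int J(f)$. By \eqref{Yprop},
\[
X(f)=2\pi\sum_{i,j}\Big[Y(z_i-z_j)-\int(Y*\omega_i)\,\omega_j\Big].
\]
Every bracket is nonnegative, since $Y$ is superharmonic. Newton's theorem gives $Y*\omega_i\leq1/(4\la_i)$, so the bracket with $j=i$ is at least $\beta-1/(4\la_i)$. If $|z_i-z_j|\leq\la_i$ for some $j\neq i$, then that bracket is at least $(1-e^{-1}-\frac14)/\la_i$, and the sum over $j$ is at least $\beta+1/(8\la_i)$.

If there is no such $j$, then $L\la_i=\dist(z_i,\Sigma)$. So $z_i$ lies within $(L+1)\la_i$ of one of the $N_\Sigma$ points fixed in Step 1. Applying \eqref{sum} at those points, we see that the sum of $1/\la_i$ over these indices is at most $C_LQ\beta N_\Sigma$. It is also at most $S$. By \eqref{NS}, we conclude that
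\begin{equation}\label{gain}
X(f)\geq2\pi\beta\nu+\frac\pi4S-\min\big\{C_L\Lambda^{-1/2}\delta(\Omega),\,CS\big\}.
\end{equation}

\noindent{\it Step 3. Isolated monopoles.}
Let $\eps<1/8$ be small in terms of $Q$, and let $R\geq\eps^{-2}$ be as in Lemma \ref{Liso}. Call $i$ \emph{isolated} if $s_i:=\eps\la_i\geq R\ell$. For isolated $i$, \eqref{sep} and Lemma \ref{Lcl} show that the cluster of $z_i$ has degree one. They also show that the ball $B_{\la_i/4}(z_i)$ meets neither $\Omega$ nor another cluster, and that these balls are disjoint. Lemma \ref{Liso} therefore gives, for $V_i:=B_{s_i}(z_i)$,
\begin{equation}\label{iso}
\delta(V_i)\geq m(\beta)-\frac{2\pi}{s_i}-\frac{\eps}{\la_i}.
\end{equation}

We now make $f$ constant on each $V_i$. Fix an isolated $i$, take $z_i=0$ and drop the index. On $B_{\la/4}$ write $f=Y+v$. There $r_j\geq\frac34\la_j$ for $j\neq i$, so $|\nabla^pv|\leq CQ\la^{-1-p}$ for $p\leq2$, by \eqref{sum} and \eqref{fi}. Let $0\leq\zeta\leq1$ be smooth, zero on $(-\infty,0]$ and one on $[1,\infty)$. Replace $f$ on $B_{2s}$ by $\tilde Y+\tilde v$, where
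\[
\tilde Y=Y(s)+\zeta\Big(\frac{r-s}{\ell}\Big)\big(Y-Y(s)\big),\qquad\tilde v=v(0)+\zeta\Big(\frac{r-s}{s}\Big)\big(v-v(0)\big).
\]
On the shell $s<r<s+\ell$ we have $|\nabla\tilde Y|+\ell|\Delta\tilde Y|\leq C/s^2$. With \eqref{Yprop}, this gives
\[
4\pi\tilde Y(0)-\int_{\R}J(\tilde Y)\geq\frac{2\pi}{s}-\frac{C\ell}{s^2}\geq\frac{2\pi}{s}-\frac{C\eps}{\la},
\]
while the same expression for $Y$ equals $2\pi\beta$. On $B_{2s}$, the gradients of $Y$ and $\tilde Y$ have $L^1$ norm at most $Cs$, and their Laplacians have $L^1$ norm at most $C$. The gradients of $v$ and $\tilde v$ are bounded by $CQ/\la^2$, and their Laplacians by $CQ/(s\la^2)$. So the terms of $\int_{B_{2s}}J$ that involve $v$ or $\tilde v$ are $O(Q^2\eps/\la)$.

Let $\tilde f$ be the result of doing this for all isolated $i$. Then
\begin{equation}\label{flat}
X(\tilde f)\geq X(f)+\sum_{i\text{ isolated}}\Big(\frac{2\pi}{s_i}-2\pi\beta\Big)-CQ^2\eps S .
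\end{equation}
For small $\eps$ we have $0\leq\tilde f\leq2/s_i$ on $B_{2s_i}(z_i)$. Thus $\tilde f\geq0$, and $\tau:=\sup\tilde f=o(1)$ by \eqref{fsup}. If $i$ is not isolated, then $\beta\leq R/(\eps\la_i)$. Hence $\sum_i\tilde f(z_i)=O(S)$, and then $\int J(\tilde f)=O(S)$ by \eqref{gain} and \eqref{flat}. The constants here depend only on $\Lambda$, $\eps$ and $R$.

\vspace{4pt}
\noindent{\it Step 4. Conclusion.}
Let $W$ be the complement of $\Omega\cup\bigcup_iV_i$. The function $\tilde f$ is constant on each isolated cluster. By \eqref{fsup}, it oscillates by $o(\beta)$ on every other retained cluster. We use Lemma \ref{Lcl} on the retained clusters and $\rho\geq-(e-\rho)$ elsewhere, and obtain
\[
\int\tilde f\rho\geq4\pi\sum_i\tilde f(z_i)-o(1)S-\tau\,\delta(W\cup\Omega)-\sum_{i\text{ isolated}}\frac2{s_i}\delta(V_i).
\]
On the other hand, $J(\tilde f)=0$ on each $V_i$. We apply \eqref{dual} with $\theta=1-\tau$ on $W$ and $\theta=1/4$ on $\Omega$. By \eqref{JO},
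\[
\int\tilde f\rho\leq(1-\tau)\delta(W)+\frac38\delta(\Omega)+\int J(\tilde f)+o(1)S .
\]
These two inequalities give, for small $\beta$,
\[
\delta(\R)\geq X(\tilde f)-o(1)S+\frac12\delta(\Omega)+\sum_{i\text{ isolated}}\Big(1-\frac2{s_i}\Big)\delta(V_i).
\]
Insert \eqref{gain}, \eqref{flat} and \eqref{iso}. The terms $2\pi/s_i$ cancel, and $m(\beta)/s_i=o(1)/\la_i$. Each index that is not isolated contributes $2\pi\beta\geq m(\beta)$. Together with \eqref{discard}, this yields
\[
\delta(\R)\geq k\,m(\beta)+\Big(\frac\pi4-CQ^2\eps-o(1)\Big)S+\Big(\frac12-C_L\Lambda^{-1/2}\Big)\delta(\Omega).
\]
We fix $\Lambda$ large, then $\eps$ small, then $R$. For $\beta$ below an absolute constant we arrive at
\[
\delta(\R)\geq k\,m(\beta)+\frac12S+\frac14\delta(\Omega).
\]
If $\Sigma\neq\emptyset$, then $\delta(\Omega)>0$. Otherwise $\nu=k\geq2$ and $S>0$. This proves Proposition \ref{P4}. \qed

\vspace{5pt}

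\noindent{\bf Proof of Theorem \ref{T2}.}
The case $k=0$ is trivial, and we may assume that $k\geq1$. In view of Theorem \ref{T1}, Lemma \ref{Lred} and Proposition \ref{P4}, it remains to prove $E_k(\beta)\leq kM(\beta)$. This follows from the usual superposition of distant monopoles (cf. \cite{JT}), which we recall.

Given $\eps>0$, use \eqref{decay} to modify the profile of $c_\beta$ so that $K=0$ and $h=1$ for $r\geq R$, with energy at most $M(\beta)+\eps$. For $r\geq R$, the connection then reduces to a connection on the oriented plane bundle $\Phi^\perp$, with magnetic field $x/|x|^3$. Choose points $z_1,\dots,z_k$ at mutual distances at least $t\gg R$, and let $\mathbf b_j=(x-z_j)/|x-z_j|^3$.

Outside the balls $B_R(z_j)$, take the tensor product of the $k$ translated plane bundles, viewed as complex line bundles. Its magnetic field is $\sum_j\mathbf b_j$. Add a trivial line spanned by a parallel unit Higgs field. On $B_{2R}(z_j)$, take the translated configuration with $A$ replaced by $A+\alpha_j\Phi$, where the real one-form $\alpha_j=O(t^{-2})$ solves $-\curl\alpha_j=\sum_{i\neq j}\mathbf b_i$. The overlaps are simply connected, and the two plane bundles have the same curvature there. So the pieces patch to a pair on an $SO(3)$ bundle over $\R$, and this bundle is trivial. The pair has charge $k$ and energy at most $k(M(\beta)+\eps)+O(1/t)$. Letting $t\to\infty$ and $\eps\to0$ completes the proof. \qed

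\section{Asymptotic Expansion of $E_k(\beta)$ as $\beta\to0$}\label{S5}
By Theorem \ref{T2} and Lemma \ref{Lup}, only a lower bound for $m(\beta)$ is missing. We obtain it by using $Y$ as the test function in \eqref{dual}.

\vspace{5pt}

\noindent{\bf Proof of Theorem \ref{T3}.}
For $c_\beta$ we have $\rho=r^{-2}\big(h(1-K^2)\big)'$. By \eqref{dual} with $\theta=1$, \eqref{Yprop} and an integration by parts,
\begin{equation}\label{low}
m(\beta)\geq\int Y\rho-2\pi\beta=2\pi\beta-4\pi\int_0^\infty|Y'|\,(1-h+hK^2)\,dr .
\end{equation}
The second equation in \eqref{ode} gives $-\Delta(1-h)\leq2K^2h/r^2$. By Newton's theorem and Lemma \ref{Lrad},
\[
r(1-h(r))\leq\int_0^\infty2K^2h\,dr\longrightarrow\int_0^\infty2K_0^2h_0\,dr=1\quad\text{as }\beta\to0,
\]
where we used $K_0'=-h_0K_0$. Recall that $|Y'|\leq\min(\beta^2/2,r^{-2})$. The term $hK^2$ and the ranges $r<1$ and $r>\ell$ therefore contribute $O(\beta^2)$ to the integral in \eqref{low}. The remaining part is at most $(\frac12+o(1))\beta^2\ln\ell$. Hence
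\[
m(\beta)\geq2\pi\beta+(2\pi+o(1))\beta^2\ln\beta .
\]
Together with Lemma \ref{Lup} and Theorem \ref{T2}, this proves \eqref{exp}. \qed

\end{document}
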